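\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\const}{{\rm const}}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\bB}{\mathbf B}
\newcommand{\se}{\mathsf e}
\newcommand{\sj}{\mathsf j}
\newcommand{\spp}{\mathsf p}
\newcommand{\sss}{\mathsf s}
\newcommand{\sv}{\mathsf v}
\newcommand{\sS}{\mathsf S}
\newcommand{\sY}{\mathsf Y}
\newcommand{\wt}{\mathbin{\bar\otimes}}
\newcommand{\one}{\mathbf 1}
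\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{Solitons and asymptotic completeness of local nets in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A Haag-Kastler net on two-dimensional Minkowski space is shown to have a complete particle interpretation if it is split for wedges and satisfies a phase space condition: states of bounded energy are locally compact, and their entropy in an interval grows at most logarithmically with its length. We assume neither a mass gap, nor the existence of particles, nor the absence of further vacua and charged sectors. Starting from one vacuum representation, we construct the other vacua and the soliton sectors between them, prove that they are massive, and show that in every sector the scattering states of solitons and neutral particles are complete at all energies.
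\end{abstract}
\tableofcontents

\section{Introduction}

Once the local algebras of a model are known, one wants to find its particles and to show that they account for all states. The sine-Gordon model, whose net was constructed in the ultraviolet finite regime by Bahns, Fredenhagen and Rejzner \cite{BFR}, displays two obstacles to this step. Its mass has to be generated by the interaction. Moreover its basic particles, the solitons, connect different vacua. The vacuum Hilbert space contains them only in neutral combinations, so that asymptotic completeness in the usual sense is expected to fail. The programme outlined at the end of \cite{BFR}, concerning charged sectors and the S-matrix, requires that both obstacles be overcome.

One way around them is to prescribe the particles and to construct the net afterwards. Lechner \cite{Lechner} obtained asymptotically complete models with factorizing S-matrices in this way. For weakly coupled $P(\phi)_2$ models, the Bethe-Salpeter method gives completeness in the two and three particle regions \cite{SZ,CD}. Soliton sectors were constructed in models by Fr\"ohlich \cite{Frohlich} and analysed algebraically by Fredenhagen \cite{Fr93}, Schlingemann \cite{Schl} and M\"uger \cite{Mueger}. There the vacua are given in advance, and completeness is not addressed.

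A second way goes back to Haag and Swieca \cite{HS}, who proposed that a particle interpretation should follow from a bound on the number of states of limited energy in a bounded region. Such conditions have become a standard tool \cite{BW,BP}, but the proposal has remained open. The closest published results we know are due to Dybalski and G\'erard \cite{DG} and to Kruse \cite{Kruse}. They assume an isolated mass shell and prove the convergence of particle detectors. In \cite{DG} this leads to a characterization of the scattering states, and pairs of charged particles are named as the first obstruction to their completeness.

In this paper we carry out the proposal in two dimensions, charged particles included. The input is a single vacuum representation with the split property for wedges and a phase space bound. We show that the states of bounded energy determine a countable family of vacua, all with a mass gap, and a massive soliton sector for each pair of them (Theorem \ref{thm:sectors}). We then prove that particles exist, that their masses accumulate only at thresholds, and that every sector is spanned by chains of particles with ordered velocities (Theorem \ref{thm:complete}). The result is model independent. We do not verify its hypotheses for the sine-Gordon model or for any other Lagrangian model.

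Several ideas are borrowed. The main tool is the exchange of the right halves of two copies of the theory, used for kink states in \cite{Schl}. The passage from an entropy bound to the split property has a precedent for spin chains \cite{Matsui}, and our local vacuum projectors resemble those of Hastings \cite{Hastings}. The bound on counting rates extends a lemma of Buchholz \cite{Buchholz}, and the energy density is obtained in the spirit of the Noether theorem of \cite{BDL}. The scattering analysis follows the scheme of Sigal-Soffer and Graf \cite{SS,Graf,DerG}, with a Mourre estimate \cite{Mourre}. Graf's vector field is replaced by an interaction Morawetz identity, of the kind introduced in \cite{CKSTT}, for the stress tensor.

The plan is as follows. Section \ref{sec:vac} states the assumptions and constructs the vacua and the soliton sectors. In Section \ref{sec:loc} we show that a state of bounded energy can be cut into pieces almost anywhere, and we construct the densities of energy and momentum. Section \ref{sec:scat} contains the scattering theory.

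\section{Vacua and soliton sectors}\label{sec:vac}

\subsection{The algebra}
Let $U_0$ be a continuous unitary representation of the proper orthochronous Poincar\'e group $\cP$ on a separable, infinite dimensional Hilbert space $\cH_0$. For $\xi=(t,x)$ we write $U_0(\xi)=e^{i(tH-xP)}$. We assume that $H\ge|P|$ and that the translation invariant vectors are the multiples of one unit vector $\Omega_0$. We use the notation $X(g)=\alpha_g(X)=U_0(g)XU_0(g)^*$ and $X(x)=X(0,x)$.

Let $\cM$ be the von Neumann algebra of the wedge $W=\{x>|t|\}$, so that $\cM(g)\subset\cM$ whenever $gW\subset W$. The algebras of double cones are the intersections $\cM(\xi)\cap\cM(\xi')'$. (For a net without Haag duality this means that we pass to the dual net.) We assume that $\Omega_0$ is cyclic for one of them. They generate an irreducible C*-algebra $\fA$. Our first hypothesis is the split property for wedges, at some distance.

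\medskip\noindent{\bf (S)} There are $d\ge1$ and a type I factor $\cN$ with $\cM(d)\subset\cN\subset\cM(-d)$.\medskip

For $y\ge x+2d$ the algebra $\cN_{[x,y]}=\cN(x)\cap\cN(y)'$ is a local type I factor. We write $\cN_r=\cN_{[-r,r]}=B(\mathcal K_r)$, and $\phi_r$ for the density matrix on $\mathcal K_r$ of a locally normal state $\phi$. The second hypothesis concerns the normal states $\phi$, pure or mixed, which are supported in the spectral subspace $\{H\le E\}$.

\medskip\noindent{\bf (P1)} For fixed $E$ and $r$ the matrices $\phi_r$ form a precompact set in the trace norm.

\smallskip\noindent{\bf (P2)} There is $\kappa>0$ such that $-\log\Tr\phi_r^2\le\kappa(E+1)\log r+\const_E$ for all $E$ and $r\ge2d$.\medskip

\begin{rem}\label{rem:box}\rm
(P1) is a compactness condition of the kind studied in \cite{BP}. (P2) is the bound suggested by counting the configurations of at most $\const\cdot E$ particles in an interval. It follows from the same bound for the von Neumann entropy. Both conditions hold if there are positive operators $h_r$ on $\mathcal K_r$ and $\mu>0$ with
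\[
\Tr\phi_rh_r\le\const\,(E+1),\qquad\log\Tr e^{-\beta h_r}\le\const\,(1+re^{-\mu\beta})\quad(\beta\ge1).
\]
Indeed, $h_r$ then has compact resolvent, and one takes $\beta=1+\mu^{-1}\log r$ in the Gibbs variational inequality. The second estimate says that the pressure is exponentially small at low temperature.
\end{rem}

We assume (S), (P1) and (P2) from now on. An operator has \emph{transfer at most $b$} if its Fourier transform with respect to time translations is supported in $[-b,b]$. We fix a Schwartz function $h\ge0$ of integral $1$ with $\supp\hat h\subset[-1,1]$ and put
\[
X_\tau=\tau^{-1}\int h(t/\tau)\,X(t,0)\,dt .
\]
This time average has transfer at most $1/\tau$.

\subsection{States}
Let $\cS_E$ be the set of states on $\fA$ which, for every $E'>E$, are weak* limits of normal states supported in $\{H\le E'\}$. It is compact, convex and translation invariant, and $\cS=\bigcup_E\cS_E$ is Poincar\'e invariant. By (P1) these states are locally normal, and weak* convergence in $\cS_E$ is norm convergence on each $\cN_r$. Hence (P2) holds on $\cS_E$, with $E+1$ in place of $E$. If $\phi\in\cS_E$ and $A\in\fA$ has transfer at most $b$, then $\phi(A^*\cdot A)$ is a multiple of a state in $\cS_{E+b}$.

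A \emph{vacuum state} is a translation invariant state whose GNS representation satisfies the spectrum condition. An extremal vacuum state is pure, its vacuum vector is unique, and it clusters in spacelike directions \cite[Ch.~4]{Araki}. Let $\{\omega_a\}_{a\in\cV}$ be the pure vacuum states in $\cS$, with GNS triples $(\pi_a,\cH_a,\Omega_a)$. The given vacuum has the label $0$. We put $\cV_E=\{a:\omega_a\in\cS_E\}$.

\begin{lemma}\label{lem:inv}
A state in $\cS_E$ which is invariant under spatial translations lies in the closed convex hull of the $\omega_a$, $a\in\cV_E$.
\end{lemma}
\begin{proof}
Let $B$ be a local observable, smeared with a Schwartz function so that its energy-momentum transfer is a compact set outside the closed forward cone. By \cite[Lemma 2.2]{Buchholz}, $\int B^*B(x)\,dx$ is bounded on every subspace of bounded energy. So an invariant $\phi\in\cS_E$ satisfies $\phi(B^*B)=0$, and it is a vacuum state by Doplicher's criterion \cite{Doplicher}.

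A vacuum state $\phi'$ dominated by a multiple of $\phi$ is given by a translation invariant vector in the GNS space of $\phi$. For every $\tau$ this vector is a limit of vectors $A_\tau\Omega_\phi$, hence $\phi'\in\cS_E$. The vacuum states in $\cS_E$ thus form a compact face of the set of all vacuum states, and the Krein-Milman theorem applies.
\end{proof}

\begin{lemma}\label{lem:gap}
In each $\cH_a$ the Hamiltonian has no spectrum in $(0,m_0)$, where $m_0=1/(4\kappa)$.
\end{lemma}
\begin{proof}
Let $a\in\cV_E$ and let $\eta>0$ be in the spectrum. By smearing a local observable in time we find $A$ with energy transfer in $[\eta/2,2\eta]$ and $\|A\Omega_a\|=1$. Then $A^*\Omega_a=0$. Fix $k$ and let $n\to\infty$. For $J\subset\{1,\dots,n\}$ with $k$ elements put $A_J=\prod_{j\in J}A(jn)$. By the uniform clustering of pure states \cite[Thm.~2.6.10]{BR}, $\|A_J\Omega_a\|\to1$ uniformly in $J$. The mean $\phi$ of the states given by these vectors lies in $\cS_{E+2k\eta}$.

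Let $r=2n^2$ and let $F_r$ be the flip in $\cN_r\wt\cN_r$. Up to normalization and an error $O(n^{-\infty})$, $\Tr\phi_r^2$ is the mean over $J,J'$ of
\[
\omega_a\otimes\omega_a\big((A_J^*A_{J'}\otimes A_{J'}^*A_J)F_r\big).
\]
If $j\in J\setminus J'$, the factor $A(jn)$ in the second copy can be commuted to the left, where it annihilates the vacuum. So the terms with $J\ne J'$ are $O(n^{-\infty})$, and $\Tr\phi_r^2=O(n^{-k})$. Now (P2) gives $k\le2\kappa(E+2k\eta+2)$ for all $k$, hence $\eta\ge m_0$.
\end{proof}

Let $T_0\in\cN\wt\cN$ be the unitary on $\cH_0\otimes\cH_0$ which flips the two copies of $\cN$. It induces an automorphism $\sigma$ of the doubled net which is trivial far to the left and exchanges the copies far to the right. The operators
\[
z(g)=T_0\,T_0(g)
\]
are local observables of the doubled net and form a strongly continuous cocycle. For $L\ge2d$, $z(0,L)$ is the flip of $\cN_{[0,L]}$.

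Let $A$ be a local observable of the doubled net and $X=T_0A$. For translation invariant $\phi,\phi'\in\cS$, the function $\xi\mapsto\phi\otimes\phi'(X^*X(\xi))$ is continuous and positive definite. Its restriction to the time axis is the Fourier transform of a measure $\mu^A_{\phi\phi'}$.

\begin{lemma}\label{lem:twist}
\begin{enumerate}
\item[(a)] $\mu^1_{\phi\phi}$ is not supported in $[m_0/2,\infty)$.
\item[(b)] For $a\ne b$, every $\mu^A_{\omega_a\omega_b}$ is supported in $[m_0/2,\infty)$.
\item[(c)] $\lim_{L\to\infty}\omega_a\otimes\omega_a(z(0,L))>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We argue as in proofs of the cluster theorem \cite{Fr85}. Put $f(\xi)=\phi\otimes\phi(z(\xi))$. Flips of nested factors commute, so $f(\xi)=f(-\xi)$ for $|x|>|t|+2d$. If the measure were supported in $[m_0/2,\infty)$, we would have
\[
f(0,L)=\int k(t)\big(f(t,L)-f(-t,-L)\big)\,dt ,
\]
where $k$ is the Fourier transform of a smooth step function. The bracket vanishes for $|t|<L-2d$, and $k$ decreases rapidly away from $t=0$. Thus $\Tr\phi_{L/2}^2=f(0,L)=O(L^{-\infty})$, contrary to (P2).

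(b), (c) Write $\mu=\mu^A_{\omega_a\omega_b}$. The operator $Y=X\,X(L)$ is local, and for fixed $t$ and large $L$
\[
Y^*Y(t,0)=C\,C(L),\qquad C=X^*X(t,0).
\]
By clustering, the spectral measures of the energy in the vectors $Y(\Omega_a\otimes\Omega_b)$ converge weakly to $\mu*\mu$. They are supported in $\{0\}\cup[m_0,\infty)$. Therefore
\[
\supp\mu\subset\{0\}\cup[m_0/2,\infty),\qquad\mu(\{0\})=\lim_{L\to\infty}|\omega_a\otimes\omega_b(Y)| .
\]
For $a=b$ and $A=1$ this and (a) prove (c). For $a\ne b$ choose a local observable with different expectations in $\omega_a$ and $\omega_b$, and let $\bar B$ be its average over the middle third of $[0,L]$. In the limit, $\Omega_a\otimes\Omega_b$ is an eigenvector of $\bar B\otimes1$ and $1\otimes\bar B$ with different eigenvalues. Since $Y$ exchanges these two operators, $\mu(\{0\})=0$.
\end{proof}

This is the last use of (P2). Let $\fA^L$ and $\fA^R$ be generated by the factors $\cN_{[-r,0]}$ and $\cN_{[0,r]}$, respectively.

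\begin{prop}\label{prop:finite}
Each $\cV_E$ is finite, and each $\omega_a$ is Poincar\'e invariant. There is a factorization $\cH_a=\cH_a^L\otimes\cH_a^R$ such that $\fA^L$ and $\fA^R$ act irreducibly on the respective factors.
\end{prop}
\begin{proof}
If $\cV_E$ were infinite, distinct vacua $\omega_{a_n}$ would converge, locally in norm, to an invariant state $\phi\in\cS_E$. The measures $\mu^1$ of the pairs $(a_n,a_{n+1})$ would converge weakly to $\mu^1_{\phi\phi}$, so Lemma \ref{lem:twist}(b) would contradict (a). Small boosts move $\omega_a$ continuously within a finite set, hence they fix it.

By Lemma \ref{lem:twist}(c), $z(0,L)$ has a nonzero weak limit point on $\cH_a\otimes\cH_a$. It intertwines $\sigma$ with the identity, so by irreducibility it is a multiple of a unitary. For $A\in\fA^L$ and $B\in\fA^R$ this unitary transforms $AB\otimes1$ into $A\otimes B$. Hence $B(\cH_a)\cong\pi_a(\fA^L)''\wt\pi_a(\fA^R)''$, and both algebras are type I factors.
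\end{proof}

\subsection{The soliton representation}
We set
\[
\cH^{L}=\bigoplus_a\cH^{L}_a,\qquad\cH^{R}=\bigoplus_b\cH^{R}_b,\qquad\cH=\cH^L\otimes\cH^R=\bigoplus_{a,b}\cH_{ab},\qquad\cH_{ab}=\cH_a^L\otimes\cH_b^R .
\]
Since $\cN_r=\cN_{[-r,0]}\wt\cN_{[0,r]}$, the space $\cH$ carries a locally normal representation $\pi$ of $\fA$. It is irreducible on each \emph{sector} $\cH_{ab}$, and $\cH_{aa}=\cH_a$. The vector states of $\cH_{ab}$ tend to $\omega_a$ at left and to $\omega_b$ at right spacelike infinity. On $\cH$ we write $\cN$ for $1\otimes B(\cH^R)$ and $T_0$ for its flip. Then $T_0$ implements $\sigma$ and maps $\cH_{ab}\otimes\cH_{cd}$ onto $\cH_{ad}\otimes\cH_{cb}$.

\begin{thm}\label{thm:sectors}
There is a continuous unitary representation $U$ of $\cP$ on $\cH$ which implements $\alpha$, preserves the sectors, fixes the $\Omega_a$, and has the following properties.
\begin{enumerate}
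\item[(a)] Orthogonally to the vacua $\Omega_a$ one has $H\ge\sqrt{P^2+m^2}$, with $m=1/(16\kappa)$.
\item[(b)] For given $a$ and $E$, only finitely many of the sectors $\cH_{ab}$, $\cH_{ba}$ contain nonzero vectors of energy at most $E$.
\item[(c)] The factors $\cN(g)=U(g)\cN U(g)^*$ obey the same inclusions as on $\cH_0$, and $\cN(x)\cap\cN(y)'=\pi(\cN_{[x,y]})$.
\item[(d)] The states of a given sector with energy at most $E$ lie in one of the sets $\cS_{E'}$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Covariance.} We begin on $\cH_0$. Given $g$ and large $r$, the algebras $\cN\cap\cN_r$ and $\cN(g)\cap\cN_r$ are infinite type I subfactors of $\cN_r$ with infinite relative commutants. So $\cN(g)=u\cN u^*$ for a unitary $u\in\cN_r$. The automorphism ${\rm Ad}\,u^*\circ\alpha_g$ preserves $\fA^L$ and $\fA^R$. Hence the GNS implementer of $\alpha_g$ on $\cH_a$ has the form $\pi_a(u)(X_a^L\otimes X_a^R)$. We define
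\[
U(g)=\pi(u)\Big(\bigoplus_aX_a^L\otimes\bigoplus_bX_b^R\Big).
\]
This operator implements $\alpha_g$. It transforms $\cN$ in the same way as $\pi(u)$ does, which gives (c). Since $\sigma(u\otimes u)(u\otimes u)^*=z(g)$, we have on $\cH\otimes\cH$
\begin{equation}\label{eq:cov}
T_0\,(U\otimes U)(g)\,T_0=z(g)\,(U\otimes U)(g).
\end{equation}
On $\cH_{aa}\otimes\cH_{bb}$ the right side is a continuous representation. Hence so is $U_{ab}\otimes U_{ba}$, and $U_{ab}$ is a continuous projective representation.

\emph{Positivity.} On $\cH_0\otimes\cH_0$ the operator $T_0z_\tau=(T_0)_\tau$ has finite transfer. Approximate $\omega_a$ and $\omega_b$ by normal states of bounded energy. It follows that the marginals of the vector $T_0z_\tau(\Omega_a\otimes\Omega_b)\in\cH_{ab}\otimes\cH_{ba}$, which is nonzero for small $\tau$, are multiples of states in $\cS$. The first marginal $\rho$ is normal on $\cH_{ab}$, and it is annihilated by all observables which lower the energy by more than a fixed amount. As the sector is irreducible, its Hamiltonian is bounded below. The same holds on $\cH_{ba}$, so $\rho$ has bounded energy. By Kaplansky's density theorem and smearing in time, the states $\rho(A^*\cdot A)$, with $A$ of transfer at most $E+\const$, approximate all vector states of energy at most $E$. This gives (d).

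By \cite{Bargmann}, a continuous projective representation of $\cP$ lifts to a true one unless $[H,P]$ is a nonzero multiple of the identity. Semiboundedness excludes this. We may therefore choose the phases of $X_b^R$, and oppositely those of $X^L_b$, so that each $U_{0b}$ is a continuous representation. Then \eqref{eq:cov} on $\cH_{aa}\otimes\cH_{0b}$ shows the same for $U_{ab}$. Its spectrum is Lorentz invariant with energy bounded below, hence lies in the forward cone.

\emph{Mass gap.} By \eqref{eq:cov}, $\mu^A_{\omega_a\omega_b}$ is the energy distribution of $T_0A(\Omega_a\otimes\Omega_b)$, and these vectors are dense in $\cH_{ab}\otimes\cH_{ba}$. So for $a\ne b$ the lowest energies in $\cH_{ab}$ and $\cH_{ba}$ add up to at least $m_0/2$. We show that they are equal.

Let $\hat\cM=\bigvee_{\xi\in W}\cN(\xi)$, and let $\Omega$ be a linear combination of all $\Omega_c$ with positive coefficients. By the Reeh-Schlieder argument $\Omega$ is cyclic for $\hat\cM$ and for $\hat\cM'$. By Borchers' theorem \cite{Borchers}, the modular conjugation transforms $U(\xi)$ into $U(-\xi)$. The projection onto the right label $c$ lies in $\hat\cM$, the one onto the left label $c$ lies in $\hat\cM'$, and the two agree on $\Omega$. So the conjugation exchanges them and maps $\cH_{ab}$ onto $\cH_{ba}$. The two sectors thus have the same spectrum. With Lemma \ref{lem:gap} and Lorentz invariance this proves (a).

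\emph{Finiteness.} If $\cH_{ab}$ contains a unit vector $\psi$ of energy at most $E$, then $\cH_{ba}$ contains such a vector $\psi'$. Let $\tau=2/m$. The vectors
\[
(T_0)_\tau\big(U(0,-L)\psi\otimes U(0,L)\psi'\big)\in\cH_{aa}\otimes\cH_{bb}
\]
have energy at most $2E+m$. Their first marginals converge, as $L\to\infty$, to that of $(T_0)_\tau(\Omega_b\otimes\Omega_b)=\gamma_b\,\Omega_b\otimes\Omega_b$. Here $\gamma_b>0$ is the trace of the square of the density matrix of $\Omega_b$ on $\cH_b^R$. By (d) for $\cH_{aa}$, the label $b$ lies in a set $\cV_{E'}$ which depends only on $a$ and $E$.
\end{proof}

From now on we work on $\cH$ and omit $\pi$. Besides (a)--(c) we need only the following consequence of (d), Lemma \ref{lem:inv} and Proposition \ref{prop:finite}.

\medskip\noindent{\bf (U)} The states of a sector with energy at most $E$ form a locally precompact set. The limit points of their spatial averages over growing intervals are mixtures of a fixed finite set of vacua.\medskip

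The \emph{doubled theory} on $\cH\otimes\cH$, with the vacua $\Omega_a\otimes\Omega_b$ and the factor $\cN\wt\cN$, also has the properties (a)--(c) and (U). For (U), note that precompactness passes from the marginals to the joint states. Moreover, a state whose marginals are normal in $\bigoplus\pi_a$ is normal in the tensor square of this type I representation. If it is translation invariant, it is therefore a mixture of product vacua.

\section{Local structure of states of bounded energy}\label{sec:loc}

We denote by $Q$ a spectral projection $\one_{[0,E]}(H)$, restricted to finitely many sectors of $\cH$ or of a tensor power. The union of the ranges is $\cD$, and $Q_0$ is the projection onto the vacua. The operators which we estimate preserve $\cD$, as do their adjoints. They are bounded on the range of each $Q$ and have finite transfer, uniformly within each family considered.

\emph{Estimates $X=O(\epsilon)$ and operator inequalities are understood on the range of an arbitrary $Q$, with constants depending on $Q$.} By Theorem \ref{thm:sectors}(b), only finitely many sectors enter such an estimate. We write $X^{(i)}$ for $X$ acting on the $i$-th tensor factor. The boost generator $K$ is normalized by $i[H,K]=P$ and $i[P,K]=H$.

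\subsection{Cuts}
\begin{defi}\rm
A sector preserving operator $X$ is \emph{almost local} if all the seminorms
\[
\|XQ\|+\|X^*Q\|+\sup_{r\ge1}\,\sup_A\,r^n\|Q[X\otimes1,A]Q\|
\]
are finite. Here $A$ runs through the unit balls of $\cN(r)\wt B(\ell^2)$ and $\cN(-r)'\wt B(\ell^2)$. A \emph{counter} is an almost local operator $C$ with $CQ_0=C^*Q_0=0$.
\end{defi}
We write $\|X\|_*$ for one of these seminorms. Its parameters may change from line to line, but do not depend on $X$.

Call a function $f$ on $\cP$ admissible if its Fourier transform in the translations is a test function of rapidity and momentum. Let $\cD_1\subset\cD$ be spanned by the vectors $\int f(g)U(g)\psi\,dg$, with $f$ admissible and $\psi\in\cN(-r)\Omega_a\cap\cN(r)'\Omega_b$ for some $r,a,b$. Any partial scalar product of $T_0(\Omega_a\otimes\Omega_b)$ with a vector in the second factor is such a $\psi$, and local observables preserve this property. So $\cD_1$ is dense. It is invariant under $K$, translations and smooth functions of $(H,P)$. For a counter $C$, $\psi\in\cD_1$ and $\epsilon>0$ the definitions give
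\begin{equation}\label{eq:cone}
\|C(t,x)\psi\|=O(|x|^{-\infty})\qquad\text{for }|x|\ge(1+\epsilon)|t| .
\end{equation}

Put $\delta=m/10$. We choose a real admissible $f$ of integral $1$ such that $T=\int f(g)T_0(g)\,dg$ has transfer at most $\delta$. Let $F$ be the flip of $\cH\otimes\cH$. Up to errors $O(r^{-\infty})$ in operator norm,
\begin{equation}\label{eq:Tloc}
T\in\cN(-r)\wt\cN(-r),\qquad FT\in\cN(r)'\wt\cN(r)' .
\end{equation}
The same holds for the commutators of $T$ with $H$, $P$ and $K$. The operator $T$ is self-adjoint and commutes with $F$. By the mass gap,
\[
T(\Omega_a\otimes\Omega_b)=\delta_{ab}\,\gamma_a\,\Omega_a\otimes\Omega_a .
\]
We define the \emph{cut} $J:\cH_{ab}\cap\cD\to\bigoplus_c\cH_{ac}\otimes\cH_{cb}$ by
\[
J=\sum_cJ_c,\qquad J_c\psi=\gamma_c^{-1}\,T(\psi\otimes\Omega_c).
\]
The sum is finite on the range of each $Q$. We have $J\Omega_a=\Omega_a\otimes\Omega_a$ and $J^*(\Omega_a\otimes\Omega_a)=\Omega_a$, and $G=1-J^*J$ is a counter.

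\begin{lemma}\label{lem:cut}
\begin{enumerate}
\item[(a)] Let $X$ be almost local. For $y\to+\infty$ and every $n$, $J(y)X-X^{(1)}J(y)$ is $O(y^{-n}\|X\|_*)$. If $XQ_0=0$, so is $X^{(2)}J(y)$. For $y\to-\infty$ the same holds with the two factors exchanged.
\item[(b)] For $x<y$, up to errors $O((y-x)^{-\infty})$,
\[
(J(x)\otimes1)J(y)=(1\otimes J(y))J(x),\qquad J(x)J(y)^*=(1\otimes J(y)^*)(J(x)\otimes1).
\]
\item[(c)] For every $Q$ there is $\ell$ such that the mean of $\|J(y)\psi\|^2$ over any interval of length at least $\ell$ is at least $\frac12\|\psi\|^2$, for all $\psi=Q\psi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:Tloc}. On three copies of $\cH$, \eqref{eq:Tloc} also gives $T_{13}(x)T_{12}(y)=T_{32}(y)T_{13}(x)+O((y-x)^{-\infty})$. Both relations in (b) result from inserting vacuum vectors.

The operator $J_c^*J_c=\gamma_c^{-2}({\rm id}\otimes\omega_c)(T^2)$ belongs to $\fA$. On the range of $Q$, $J^*J$ is the sum of these operators over any sufficiently large finite set of labels. This sum has expectation $1$ in each vacuum of that set, so (c) follows from (U).
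\end{proof}

For an interval $I=[x,y]$ and a bounded sector preserving operator $Y$ of finite transfer we put
\[
J_I=(1\otimes J(y))J(x),\qquad\Theta_I(Y)=J_I^*\,Y^{(2)}J_I,\qquad B_I=(1-Q_0)^{(2)}J_I .
\]
By \eqref{eq:Tloc}, the commutators of $\Theta_I(Y)$ with $\cN(y+r)$ and $\cN(x-r)'$ are $O(r^{-\infty}\|Y\|)$, uniformly in $I$. If $\psi$ has energy at most $E$, then the outer factors of $B_I\psi$ together have energy at most $E-m+2\delta$.

\subsection{Counting rates}
Let $r_k=4^k$ for $k\ge0$. The time averages
\[
\Gamma_k=\Theta_{[-r_k,r_k]}(Q_0)_{2^k},\qquad\Lambda_k=1-\Gamma_k
\]
test whether the state is locally a vacuum. The $\Lambda_k$ are counters, and their transfers are summable. For any fixed $N\ge2$ we set
\[
\nu_x(\psi)^2=\sum_kr_k^{-N}\|\Lambda_k(x)\psi\|^2 .
\]

\begin{prop}\label{prop:count}
\begin{enumerate}
\item[(a)] For every counter $C$, $|\langle\phi,C(x)\psi\rangle|\le\const\,\|C\|_*\,\nu_x(\phi)\,\nu_x(\psi)$. Such a bound also holds for any operator $R$ for which $R^*R$ and $RR^*$ are counters.
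\item[(b)] $\int\|B_{I+x}\psi\|^2dx\le\const\,|I|\,\|\psi\|^2$ for $|I|\ge1$, and $\int\nu_x(\psi)^2dx\le\const\,\|\psi\|^2$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Put $\Pi_k=\Gamma_0\cdots\Gamma_{k-1}$. The transfers being summable, $\Pi_k=O(\const^k)$, which is a fixed power of $r_k$. Consider $Y=C\Pi_{k-1}$. It annihilates the vacua. Its commutators with operators localized beyond $\pm r_{k-1}/2$ are $O(r_k^{-n}\|C\|_*)$ for every $n$.

Let $I=[-r_{k-1},r_{k-1}]$. As in Lemma \ref{lem:cut}(a) we can move $Y$ through $J_I^*$ to the middle factor, where it meets $Q_0$. This remains true for time translates of $J_I$ with $|t|\le r_{k-1}/4$, and the other times have weight $O(r_k^{-\infty})$ in $\Gamma_{k-1}$. Hence $C\Pi_k=O(r_k^{-n}\|C\|_*)$, and likewise for $C^*$. Since $1=\sum_{k<l}\Pi_k\Lambda_k+\Pi_l$, we obtain
\[
C=\sum_{j,k}\Lambda_j\,(\Pi_j^*C\Pi_k)\,\Lambda_k ,\qquad\Pi_j^*C\Pi_k=O\big((r_jr_k)^{-n}\|C\|_*\big).
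\]
This proves the bound. For $R$ one estimates $R\Pi_k$ and $R^*\Pi_k$ by means of $R^*R\,\Pi_k$ and $RR^*\Pi_k$.

(b) We prove the first estimate by induction on the energy, in steps of $m/2$. For energy below $m/2$ we have $B_I\psi=0$. Write $B_x=B_{I+x}$ and $\mathsf N=\int_\Delta B_x^*B_x\,dx$, where $\Delta$ is a bounded interval. Then
\[
\|\mathsf N\psi\|^2=\int_{\Delta^2}\langle B_x\psi,B_xB_y^*B_y\psi\rangle\,dx\,dy .
\]
The region $|x-y|\le2|I|$ contributes at most $\const\,|I|\langle\psi,\mathsf N\psi\rangle$. For $y>x+2|I|$, Lemma \ref{lem:cut}(b) replaces the integrand by
\[
\langle B_y^{(3)}B_x\psi,\,B_x^{(1)}B_y\psi\rangle+O\big((y-x)^{-2}\big)\|B_x\psi\|\,\|B_y\psi\| ,
\]
and the remaining region is symmetric. The outer factors have lower energy. By the Schwarz inequality and the induction hypothesis, these regions also contribute at most $\const\,|I|\langle\psi,\mathsf N\psi\rangle$. For a unit vector, $\langle\psi,\mathsf N\psi\rangle^2\le\|\mathsf N\psi\|^2$, and the estimate follows.

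For the second estimate fix a large $\ell$. Given $k$, let $r=\max(r_k,\ell)$, and let $I=[-y,y']$ with $y,y'$ independent and uniformly distributed in $[2r,3r]$. By Lemma \ref{lem:cut}(c), applied twice, $\|\Lambda_k\psi\|^2$ is at most four times the mean of $\|J_I\Lambda_k\psi\|^2$. Moreover
\[
J_I\Lambda_k=\Lambda_k^{(2)}B_I+R ,
\]
where $R$ annihilates the vacua and is $O(r^{-\infty})$. Since $R^*R$ is localized within distance $4r$, up to rapidly decreasing tails, it is a counter with seminorms $O(r^{-\infty})$. By (a), $\|R\psi\|^2\le\const\,r^{-1}\nu_0(\psi)^2$. We translate, integrate over $\Delta$ and sum over $k$ with the weights $r_k^{-N}$. This gives
\[
\int_\Delta\nu_x(\psi)^2dx\le\const\,\ell\,\|\psi\|^2+\const\,\ell^{-1}\int_\Delta\nu_x(\psi)^2dx ,
\]
with constants independent of $\ell$ and $\Delta$. The last term is absorbed for large $\ell$.
\end{proof}

For a counter $C$ and a bounded function $f$, the operator $C[f]=\int f(x)C(x)\,dx$ is thus well defined and $O(\|f\|_\infty\|C\|_*)$. For a length $L\ge1$ we define
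\[
\bB\psi=(B_{[y,y+L]}\psi)_{y\in\R}\in L^2(\R,dy/L;\cH^{\otimes3}).
\]
Then $\bB=O(1)$, uniformly in $L$.

\begin{lemma}\label{lem:loc}
Let $C$ be a counter and $\epsilon=\|C\|_*(\|f\|_\infty L^{-1/2}+L\|f'\|_\infty)$.
\begin{enumerate}
\item[(a)] $\bB\,C[f]=\big(C[f]^{(1)}+f(y)\,C[1]^{(2)}+C[f]^{(3)}\big)\bB+O(\epsilon)$.
\item[(b)] $C[f]=\bB^*f(y)\,C[1]^{(2)}\bB+O(\epsilon)$.
\item[(c)] There are finite rank projections $\Xi_n$, spanned by vectors of $\cD_1$ orthogonal to the vacua, such that $\|(1-\Xi_n)^{(2)}\bB Q\|\to0$ for fixed $L$ and $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
We normalize $C$, and take all functions to be bounded by $1$. If $g_1=f$ to the left of $y$ and $g_2=f$ to the right of $y$, then
\[
J(y)C[f]=\big(C[g_1]^{(1)}+C[g_2]^{(2)}\big)J(y)+R(y).
\]
Here $R(y)$ is an integral over $x$ of the expressions in Lemma \ref{lem:cut}(a), with $X=C(x)$. They decrease rapidly in $|x-y|$. Hence $R^*R(y)$ and $J^*R(y)$ are counters located at $y$, with bounded seminorms.

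Let $y'=y+L$ and $\bar\nu=\nu_y+\nu_{y'}$. For any counter $X$,
\[
J(y)^*X(y')^{(2)}J(y)=(1-G(y))X(y')+X' ,
\]
where $X'$ is $O(L^{-n})$ and is localized within distance $2L$ of $y'$, up to the tails of $X$ and $J$. So $X'$ is a counter at $y'$ with $\|X'\|_*\le\const\|X\|_*$. The matrix elements of the left side are therefore bounded by $\const\,\|X\|_*\bar\nu(\phi)\bar\nu(\psi)$.

We now cut twice, at the ends of $I=[y,y']$. If $g_1,g_2,g_3$ agree with $f$ to the left of $I$, in $I$ and to the right of $I$, respectively, then
\begin{equation}\label{eq:double}
J_IC[f]=\sum_{i=1}^3C[g_i]^{(i)}J_I+R_I,\qquad R_I=J(y')^{(2)}R(y)+R(y')^{(2)}J(y).
\end{equation}
The preceding bound, with $X=R^*R$, $J^*R$ and $G^2$, gives
\[
\|R_I\psi\|+\|(J_I^*J_I-1)\psi\|\le\const\,\bar\nu(\psi),\qquad|\langle J_I\phi,R_I\psi\rangle|\le\const\,\bar\nu(\phi)\bar\nu(\psi).
\]
Also $\int\bar\nu(\psi)^2dy/L\le\const\,\|\psi\|^2/L$. Choose $g_2=f$ in $I$ and $g_2=f(y)$ outside, so that $\|g_2-f(y)\|_\infty\le L\|f'\|_\infty$. With $g_1=g_3=f$, \eqref{eq:double} proves (a). With $f\one_I$ in place of $f$ and $g_1=g_3=0$ it gives
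\[
B_I^*C[g_2]^{(2)}B_I=C[f\one_I]+(J_I^*J_I-1)C[f\one_I]-J_I^*R_I .
\]
By Proposition \ref{prop:count}, $\|C[f\one_I]\psi\|^2\le\const\int_I\nu_x(\psi)^2dx$. Integration with $dy/L$ yields (b).

For (c) let $\Xi_n$ increase to $1-Q_0$, each spanning vector lying in one sector and in one of the energy intervals $(j,j+1)$. The positive counters $X_n=\Theta_{[0,L]}(1-Q_0-\Xi_n)$ have bounded transfer and bounded seminorms. By truncating $T$ we approximate them, uniformly in $n$, by a bounded weakly null sequence in some $\cN_r$. The compactness in (U) gives $\|QX_nQ\|\to0$ for all $Q$. Hence all seminorms of $X_n$ tend to zero, and so does $\|QX_n[1]Q\|$.
\end{proof}

\subsection{The densities of energy and momentum}
\begin{prop}\label{prop:dens}
There are self-adjoint counters $\se,\sj,\spp,\sss$ with
\[
\partial_t\se+\partial_x\sj=0,\quad\partial_t\spp+\partial_x\sss=0,\quad\se[1]=H,\quad\spp[1]=P,\quad\sj_\tau[1]=P+O(1/\tau).
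\]
\end{prop}
\begin{proof}
Let $\langle X\rangle_k=\int4^{-k}h(2^{-k}t)h(2^{-k}x)X(t,x)\,dt\,dx$ and $G_k=\langle G\rangle_k$. By Proposition \ref{prop:count}, $G_k=O(2^{-k})$, and the transfers are summable. So $G_0\cdots G_{k-1}$ decreases faster than any power of $2^k$, even if one factor is omitted, and $\sum_kG_0\cdots G_{k-1}(1-G_k)=1$. For $Y=H$ or $Y=P$ define
\[
Y_R=\sum_kG_0\cdots G_{k-1}\langle J^*Y^{(2)}J\rangle_k,\qquad Y_L=Y-Y_R .
\]
With $J'=(Y^{(1)}+Y^{(2)})J-JY$, the operator $Y_L$ is the same series with $J^*Y^{(1)}J-J^*J'$ in place of $J^*Y^{(2)}J$. By \eqref{eq:Tloc}, $Y_R$ satisfies the commutator bounds of an almost local operator with respect to $\cN(-r)'$, and $Y_L$ satisfies them with respect to $\cN(r)$. Both operators and their adjoints annihilate the vacua. We replace them by their real parts.

On the range of $Q$, a derivative is an average of translates against a Schwartz function, so it inherits these bounds. Since $\partial Y_R=-\partial Y_L$, the operators
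\[
\se=-\partial_xH_R,\quad\sj=\partial_tH_R,\quad\spp=-\partial_xP_R,\quad\sss=\partial_tP_R
\]
are counters, and they obey the conservation laws. Testing on $\cD_1$ shows that, weakly, $Y_R(x)\to0$ for $x\to+\infty$ and $Y_L(x)\to0$ for $x\to-\infty$. Hence $\se[1]=H$ and $\spp[1]=P$.

By \eqref{eq:cone}, $D=K-\int x\,\se(x)\,dx$ is a symmetric operator on $\cD_1$ of finite transfer. It commutes with spatial translations, and $i[H,D]=P-\sj[1]$. The last assertion follows once $D$ is bounded on the range of each $Q$. We show this by induction on the energy, in steps of $m/2$. On the vacua $D=0$.

By Lemma \ref{lem:loc}(b) for $C=\se$, $\bB$ is bounded below orthogonally to the vacua when $L$ is large. By (c) there are finitely many $\chi_i\in\cD_1$, orthogonal to the vacua, such that the operators $B_i=(1\otimes\langle\chi_i|\otimes1)J_{[0,L]}$ satisfy
\[
\|D\psi\|^2\le\const\sum_i\int\|B_i(y)D\psi\|^2dy .
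\]
Tested against $\cD_1\otimes\cD_1$, we have $B_iD=(D^{(1)}+D^{(2)})B_i+R_i$. The remainder $R_i$ consists of three kinds of terms. The first is $(1\otimes\langle D\chi_i|\otimes1)J_{[0,L]}$. In the second, one factor $T$ is replaced by its commutator with $K$. The third comes from $R_I$ in \eqref{eq:double} with $f=g_1=g_2=g_3=x$; this identity follows by removing a cutoff on $x$, since the integrand of $R_I$ decreases rapidly. For each term $R$, the operator $R^*R$ is a counter. So $\|R_i(y)\psi\|\le\const\,\nu_y(\psi)$. As $B_i$ lowers the energy by more than $m/2$, the induction hypothesis and Proposition \ref{prop:count} bound $\|D\psi\|$.
\end{proof}

The rest of the paper uses only the stated properties of these densities. In the doubled theory we take the densities $\se^{(1)}+\se^{(2)}$ etc., which have the same properties and commute with $F$.

\section{Scattering theory}\label{sec:scat}

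\subsection{Positivity of the virial}
We define the internal virial by
\[
V_\tau=\sss_\tau[1]-P^2/H ,
\]
where $P^2/H=0$ on the vacua. It is $O(1)$, it commutes with $P$, and $[H,V_\tau]=O(1/\tau)$.

\begin{prop}\label{prop:virial}
For every $Q$ there is $\epsilon>0$ such that $V_\tau\ge-\const\,\tau^{-\epsilon}$ for $\tau\ge1$.
\end{prop}
\begin{proof}
We use induction on the energy $E$, in steps of $m/2$. For $E<m$ there is nothing to prove. All densities in this proof are averaged over the time $\tau$, so their seminorms are $O(\tau^n)$. Let $R\ge1$ and $L=R^{2/3}$, and let $\eta$ denote a quantity of the form $\const\,(\tau^{-\epsilon}+\tau^nR^{-1/3})$.

By the induction hypothesis and completion of the square, the operator matrix
\begin{equation}\label{eq:matrix}
\begin{pmatrix}\se[f]&\spp[f]\\ \spp[f]&\sss[f]\end{pmatrix}
\end{equation}
with $f=1$ is bounded below by $-\eta$ up to the energy $E-m/2$. By Lemma \ref{lem:loc}(b), the same holds up to the energy $E-m+2\delta$ for all bounded $f\ge0$ with $|f'|\le\const/R$.

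Let $\zeta$ be an even test function which decreases on $[0,\infty)$, with $\zeta(0)=1$. Put $k(x)=x\zeta(x/R)$ and $w=1-k'$. Then $w$ is even, $w\ge0$ and $w(0)=0$. By Fourier decomposition of $k$, the operator
\[
\mathsf M=\iint k(x-x')\,\se(x)\,\spp(x')\,dx\,dx'
\]
is $O(R)$. The conservation laws give
\begin{equation}\label{eq:mor}
i[H,\mathsf M]+H\sss[1]-\sj[1]P=\iint w(x-x')\big(\se(x)\sss(x')-\sj(x)\spp(x')\big)\,dx\,dx' .
\end{equation}
Write $w(x)=\int e^{iqx}d\varpi(q)$, where $\varpi$ has bounded variation and $\int|q|\,|d\varpi|\le\const/R$. For two densities $C,C'$, we apply Lemma \ref{lem:loc}(b) to the first factor of $C[e^{iq\cdot}]\,C'[e^{-iq\cdot}]$ and Lemma \ref{lem:loc}(a) to the second. With $w_y=w(y-\cdot)$, and because $w(0)=0$, this gives
\[
\iint w(x-x')\,C(x)C'(x')\,dx\,dx'=\bB^*\,C[1]^{(2)}\big(C'[w_y]^{(1)}+C'[w_y]^{(3)}\big)\bB+O(\eta).
\]
The right side is self-adjoint up to $O(\eta)$, while taking the adjoint on the left exchanges $C$ and $C'$. Using also $\sj[1]=P+O(1/\tau)$, we find that the right side of \eqref{eq:mor} equals
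\[
\frac12\sum_{i=1,3}\bB^*\Big(H^{(2)}\sss[w_y]^{(i)}+\sss[1]^{(2)}\se[w_y]^{(i)}-2P^{(2)}\spp[w_y]^{(i)}\Big)\bB+O(\eta).
\]
The bracket vanishes unless the factors $2$ and $i$ are both orthogonal to the vacua. In that case each of them has energy at most $E-m+2\delta$. The bracket is the compression of the tensor product of two matrices \eqref{eq:matrix} by the antisymmetric vector in $\C^2\otimes\C^2$. It is therefore bounded below by $-\eta$.

Finally we average the real part of \eqref{eq:mor} over a time $\tau'\ge R$. The commutator becomes $O(R/\tau')$, and $(\sss_\tau)_{\tau'}[1]=\sss_{\tau'}[1]+O(\tau/\tau')$. Orthogonally to the vacua we multiply on both sides by $H^{-1/2}$, which commutes with $\sss_{\tau'}[1]$ up to $O(1/\tau')$. This yields
\[
V_{\tau'}\ge-\eta-\const\,(R+\tau)/\tau' .
\]
Take $R=\tau'^{1/2}$, and for $\tau$ a sufficiently small power of $\tau'$.
\end{proof}

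\subsection{Asymptotic cuts}
For $t\ge1$ let $\tau=\tau(t)$ be the largest power of $2$ not exceeding $t^\alpha$. For a density $C$ and a function $f$ of the velocity $u$ we put
\[
C\{f\}=\int f(x/t)\,C_\tau(t,x)\,dx .
\]
We use Lemma \ref{lem:loc} at time $t$, with $L=t^{2/3}$ and $u=y/t$. Given $Q$, we choose $\alpha>0$ so small that its errors are $O(t^{-\epsilon})$ for some $\epsilon>0$. The signs $\simeq$ and $\lesssim$ denote relations which hold up to such errors.

By the conservation laws, time averaging changes $\se\{f\}$ and $\spp\{f\}$ by $O(\tau/t)$. So their limits do not depend on $\alpha$. Their jumps at the discontinuities of $\tau(t)$ are summable, and we disregard them when we differentiate. For test functions $f,g$ define
\[
\sY\{f\}=\spp\{f\}-\se\{uf\},\qquad\sS\{f\}=\sss\{f\}-2\spp\{uf\}+\se\{u^2f\}.
\]
Lemma \ref{lem:loc}(b) gives $\sj\{f\}\simeq\spp\{f\}$ and
\begin{gather*}
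\se\{f\}\simeq\bB^*f(u)H^{(2)}\bB,\qquad\sY\{f\}\simeq\bB^*f(u)(P-uH)^{(2)}\bB,\\
\sS\{f\}\simeq\bB^*f(u)\big(V_\tau+(P-uH)^2/H\big)^{(2)}\bB .
\end{gather*}
Together with Proposition \ref{prop:virial} this shows
\begin{equation}\label{eq:pos}
\se\{f\}\gtrsim0,\quad\sS\{f\}\gtrsim0\quad(f\ge0),\qquad\sY\{g\}^2\lesssim\const\,\sS\{f\}\quad(g^2\le f).
\end{equation}
Combining both parts of the lemma, we also get
\begin{equation}\label{eq:prod}
C\{f\}\,\se\{g\}\simeq\bB^*f(u)\,C_\tau[1]^{(2)}\big(\se\{g\}^{(1)}+g(u)H^{(2)}+\se\{g\}^{(3)}\big)\bB .
\end{equation}
Since $[H,C_\tau]=O(1/\tau)$, it follows that $[\se\{g\},C\{f\}]\simeq0$. Finally, the conservation laws yield
\begin{equation}\label{eq:der}
t\frac{d}{dt}\se\{g\}\simeq\sY\{g'\},\qquad t\frac{d}{dt}\big(\se\{g-ug'\}+\spp\{g'\}\big)\simeq\sS\{g''\}.
\end{equation}
The second relation holds whenever $g''$ has compact support, and the operator in brackets is then $O(1)$. Choosing $g''=f\ge0$ we obtain the propagation estimate
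\begin{equation}\label{eq:prop}
\int_1^\infty|\langle\psi,\sS\{f\}\psi\rangle|\,\frac{dt}{t}\le\const\,\|\psi\|^2 .
\end{equation}

For a test function $g$, \eqref{eq:pos}, \eqref{eq:der} and \eqref{eq:prop} show that $\se\{g\}+\sY\{g'\}$ converges weakly. Since it is $\simeq\frac{d}{dt}(t\,\se\{g\})$, its Ces\`aro mean $\se\{g\}$ converges weakly to the same limit, which we call $\cE(g)$. Hence $\sY\{g'\}\to0$ weakly. By \eqref{eq:cone}, $C\{f\}\to0$ strongly on $\cD$ if $f$ is bounded and vanishes near $[-1,1]$. Therefore $\cE$ is a positive operator valued measure on $[-1,1]$, and
\[
\spp\{g\}\to\cE(ug),\qquad\cE(1)=H,\qquad\cE(u)=P .
\]
It commutes with translations and describes the asymptotic distribution of energy over velocities. We call $v$ \emph{regular} if $\cE(\{v\})=0$. By separability all but countably many $v$ are regular.

\begin{prop}\label{prop:limit}
For regular $v$, the operators $J(t,vt)$ and their adjoints converge strongly on $\cD$ as $t\to\infty$. The limit $J_v$ is isometric and intertwines the translations.
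\end{prop}
\begin{proof}
It suffices for the convergence to treat $T(t,vt)$, and we work in the doubled theory. Let $k\ge0$ be a test function. We apply Lemma \ref{lem:loc}(b) to the counters $\Lambda_i^2$, whose seminorms grow like a power of $r_i$, and use $H^{(2)}\ge m$. For large $N$ the sum over $i$ gives
\begin{equation}\label{eq:window}
\int k(x/t)\,\nu_{t,x}(\Psi)^2dx\lesssim\const\,\langle\Psi,\se\{k\}\Psi\rangle .
\end{equation}
Here $\nu_{t,x}$ is the time translate of $\nu_x$, and the constant does not depend on $k$. The derivatives of $T$ annihilate the vacua, and Proposition \ref{prop:count}(a) applies to them. So if $k\ge1$ near $[v_1,v_2]$, then
\begin{equation}\label{eq:star}
\|(T(t,v_1t)-T(t,v_2t))\Psi\|^2\lesssim\const\,\langle\Psi,\se\{k\}\Psi\rangle .
\end{equation}

Now let $k$ have integral $1$ and support near $v$. Let $g\ge0$ be a test function which equals $1$ near $v$ and near $\supp k$. Let $\chi$ be a real test function with support in $(-m,m)$ which equals $1$ near $0$. We put
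\[
\bar T=\int k(u)\,T(t,ut)\,du,\qquad Z=\se\{g\},\qquad\sY=\sY\{g'\}.
\]
To define $\chi(Z)$, we compress $Z$ to the range of a large $Q$. The time averaged operators commute with smooth functions of $H$ up to $O(t^{-\epsilon})$. By Duhamel's formula so does $\chi(Z)$. Hence the compression can be ignored in finite products acting on vectors of much lower energy, and only such vectors need to be tested.

By \eqref{eq:prod} and $H^{(2)}\ge m$ we have ${\rm Re}\,\se\{k\}(m-Z)\lesssim0$. Multiply on both sides by $(m-Z)^{-1/2}\chi(Z)$, which commutes with $\se\{k\}$ up to $O(t^{-\epsilon})$. This gives $\chi(Z)\se\{k\}\chi(Z)\simeq0$, and likewise for $\chi'$. Since
\[
t\frac{d\bar T}{dt}=\int k(x/t)\Big(\partial_t+\frac xt\partial_x\Big)T(t,x)\,dx ,
\]
Proposition \ref{prop:count} and \eqref{eq:window} imply $t\frac{d\bar T}{dt}\chi(Z)\simeq0$ and $t\frac{d\bar T}{dt}\chi'(Z)\simeq0$. For $W=\bar T(\chi(Z)+\chi'(Z)\sY)$, the relations \eqref{eq:der} and $[Z,\sY]\simeq0$ now give
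\[
t\frac{dW}{dt}\simeq\bar T\big(\chi''(Z)\sY^2+\chi'(Z)\sS\{g''\}\big),\qquad\frac{d}{dt}\big(t\,\bar T\chi(Z)\big)\simeq W .
\]

Choose a test function $f\ge|g''|+g'^2$ supported away from $\supp k$. By \eqref{eq:pos}, $A=\sS\{f\}+\const\,t^{-\epsilon}$ is positive and dominates $\pm\sS\{g''\}$ and a multiple of $\sY^2$. The densities commute with $F$, so by \eqref{eq:Tloc} $\bar T$ commutes with $\sY$ and $A$ up to $O(t^{-\infty})$. The functions of $Z$ commute with them up to $O(t^{-\epsilon})$. The integral formula for the square root gives $\|[A^{1/2},X]\|^2\le\const\,\|X\|\,\|[A,X]\|$, so the same holds for $A^{1/2}$, with a smaller $\epsilon$. Therefore
\[
\Big|\Big\langle\Phi,t\frac{dW}{dt}\Psi\Big\rangle\Big|\le\const\,\|A^{1/2}\Phi\|\,\|A^{1/2}\Psi\|+\const\,t^{-\epsilon}\|\Phi\|\,\|\Psi\| .
\]
By \eqref{eq:prop} and the Schwarz inequality, $W\Psi$ converges in norm. So does its Ces\`aro mean $\bar T\chi(Z)\Psi$.

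We have $\|(1-\chi(Z))\Psi\|^2\le\const\,\langle\Psi,Z\Psi\rangle+o(1)$. Together with \eqref{eq:star} this gives
\[
\limsup_{t\to\infty}\|T(t,vt)\Psi-\bar T\chi(Z)\Psi\|^2\le\const\,\langle\Psi,\cE(g)\Psi\rangle ,
\]
provided that $g=1$ near the convex hull of $v$ and $\supp k$. The right side tends to zero as $g\le1$ shrinks to the regular point $v$. So $T(t,vt)\Psi$ is a Cauchy family. In the same way, \eqref{eq:window} shows that $G(t,vt)$ and the derivatives of $T$ at $(t,vt)$ tend strongly to zero. This proves the remaining assertions.
\end{proof}

Let $\cH^{<v}$ and $\cH^{>v}$ be the closures of the kernels of $\cE([v,\infty))$ and $\cE((-\infty,v])$. They are translation invariant. The outgoing product is defined as in Haag-Ruelle theory, with operators localized in wedges.

\begin{defi}\rm
Let $v_1<v_2$, and let $A_t'\in\cN(t,v_1t)'$ and $A_t\in\cN(t,v_2t)$ be bounded families with $A_t'\Omega_c\to\psi$ and $A_t\Omega_c\to\chi$. We set
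\[
\psi\times\chi=\lim_{t\to\infty}A_t'A_t\Omega_c .
\]
\end{defi}

\begin{prop}\label{prop:product}
This limit exists and equals $J_v^*(\psi\otimes\chi)$ for regular $v\in(v_1,v_2)$. For every regular $v$, the product extends by continuity to a unitary
\[
J_v^*:\bigoplus_c\cH_{ac}^{<v}\otimes\cH_{cb}^{>v}\to\cH_{ab}.
\]
It is associative, the vacua act as units, and $\cE$ is additive on products.
\end{prop}
\begin{proof}
By \eqref{eq:Tloc}, up to errors $O(t^{-\infty})$, the bounded operator $J_c(t,vt)$ maps $A'_tA_t\Omega_c$ to $A'_t\Omega_c\otimes A_t\Omega_c$, and its adjoint maps the second vector to the first. Both operators converge strongly. So the limit exists, and $J_v(\psi\times\chi)=\psi\otimes\chi$.

If $\supp g\subset(-\infty,v)$, Lemma \ref{lem:cut}(a) gives $J_v\cE(g)=\cE(g)^{(1)}J_v$ and $\cE(g)^{(2)}J_v=0$. The mirror statement holds to the right of $v$. So $\cE$ is additive, and the range of $J_v$ lies in the stated direct sum.

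For $\chi\in\cH_{cb}^{>v}\cap\cD$, \eqref{eq:star} gives $J_v\chi=J_{-2}\chi$. By \eqref{eq:Tloc} and the density of $\bigcup_r\cN(-r)\Omega_c$, this vector is $\Omega_c\otimes\chi$. For regular $v'>v$, the operators $J_c(t,v't)^*(\,\cdot\otimes\chi)$ are bounded. They lie within $O(t^{-\infty})$ of $\cN(t,v_2t)$ if $v<v_2<v'$. They map $\Omega_c$, in the limit, to $J_{v'}^*(\Omega_c\otimes\chi)$. By \eqref{eq:star} this tends to $\chi$ as $v'\downarrow v$. Thus the vectors $\chi$ of the definition, with $v_2>v$, are dense in $\cH^{>v}$. The same argument with $FT$ applies to $\cH^{<v}$, so $J_v$ is onto. Associativity is the limit of the first relation in Lemma \ref{lem:cut}(b).
\end{proof}

For ordinary Haag-Ruelle operators with disjoint velocity supports, the first step of this proof applies as well, since their norms grow only polynomially. Our products therefore reproduce the usual scattering states.

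\subsection{Particles and completeness}
Let $M=\sqrt{H^2-P^2}$ and $\sv=P/H$. The \emph{one particle space} $\cH^1_{ab}$ is the closed span of the eigenvectors of $M$ in $\cH_{ab}$ which are orthogonal to the vacua. Let $\Sigma_{ab}$ be the closure of the set of sums $\mu_1+\dots+\mu_n$, $n\ge1$, where $\mu_i$ is an eigenvalue of $M$ in $\cH^1_{c_{i-1}c_i}$, with $c_0=a$ and $c_n=b$. The \emph{thresholds} are the points of
\[
\Sigma'_{ab}=\bigcup_c(\Sigma_{ac}+\Sigma_{cb})\subset\Sigma_{ab}.
\]
This union is locally finite, hence closed. The ordered Fock space is
\[
\mathcal F_{ab}=\delta_{ab}\,\C\Omega_a\oplus\bigoplus_{n\ge1}\ \bigoplus_{c_1,\dots,c_{n-1}}\one\big(\sv^{(1)}<\dots<\sv^{(n)}\big)\,\cH^1_{ac_1}\otimes\cH^1_{c_1c_2}\otimes\dots\otimes\cH^1_{c_{n-1}b}.
\]

\begin{thm}\label{thm:complete}
Assume {\rm(S), (P1)} and {\rm(P2)}, and let $a,b\in\cV$.
\begin{enumerate}
\item[(a)] The set $\Sigma_{ab}$ is countable. Away from the thresholds, the particle masses in $\cH_{ab}$ have finite multiplicity and do not accumulate.
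\item[(b)] The outgoing product $\chi_1\times\dots\times\chi_n$ is defined for one particle vectors with ordered, disjoint velocity supports. It extends to a unitary from $\mathcal F_{ab}$ onto $\cH_{ab}$ which intertwines the translations.
\end{enumerate}
The same holds for incoming products, with the reverse order of velocities. In particular the S-matrix is unitary in every sector.
\end{thm}

The proof needs two more steps. Call $\psi\in\cD$ \emph{indivisible} if $Q_0\psi=0$ and $\big((1-Q_0)\otimes(1-Q_0)\big)J_v\psi=0$ for all regular $v$. This property is preserved by bounded functions of $(H,P)$.

\begin{lemma}\label{lem:indiv}
One particle vectors in $\cD$ are indivisible. If $\psi$ is indivisible, then $\cE(g)\psi=Hg(\sv)\psi$, and there are $t_n,\tau_n\to\infty$ with $\langle\psi,V_{\tau_n}(t_n,0)\psi\rangle\to0$.
\end{lemma}
\begin{proof}
Orthogonally to the vacua, the rapidity and $K$ form a Weyl pair which commutes with $M$. So on two such factors the relative rapidity has Lebesgue spectrum, jointly with the two masses. The total mass then has no eigenvectors, which proves the first claim.

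Let $\psi\in\cH_{ab}$ be indivisible. By Proposition \ref{prop:product}, $\psi=\psi^-+\psi^+$ with $\psi^-\in\cH^{<v}$ and $\psi^+\in\cH^{>v}$. The operator $P-vH=\cE(u-v)$ is nonpositive on $\cH^{<v}$ and nonnegative on $\cH^{>v}$. Hence $\psi^-=\one(\sv<v)\psi$. For an interval $I$ with regular end points, the measure $\cE$ on $\one_I(\sv)\psi$ is therefore carried by $\bar I$. Riemann sums give $\cE(g)\psi=Hg(\sv)\psi$.

Let $f\ge0$ equal $1$ near $[-1,1]$. By \eqref{eq:prop}, $\langle\psi,\sS\{f\}\psi\rangle\to0$ along a sequence $t_n$. Along it the expectation of $\sss\{f\}$ tends to $\langle\psi,\cE(u^2)\psi\rangle=\langle\psi,P^2H^{-1}\psi\rangle$, and $\sss\{1-f\}\psi\to0$.
\end{proof}

\begin{prop}\label{prop:mourre}
Let $q$ be a point of the forward cone with mass $\mu\ge m$, $\mu\notin\Sigma_{ab}'$. There are a neighbourhood $\Delta$ of $q$, a number $\theta>0$ and finitely many $\phi_i\in\cH_{ab}$ in the domain of $K$ such that, for all large $\tau$,
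\begin{equation}\label{eq:mourre}
\langle\psi,V_\tau\psi\rangle\ge\theta-\sum_i\|\Pi\phi_i\|\,\|\Pi K\phi_i\| .
\end{equation}
Here $\Pi$ is any Poincar\'e invariant projection, and $\psi\in\Pi\cH_{ab}$ is any unit vector with energy-momentum in $\Delta$. If $\mu\notin\Sigma_{ab}$, then $V_\tau\ge\theta/2$ for large $\tau$ on the spectral subspace of a smaller neighbourhood.
\end{prop}
\begin{proof}
The last statement follows by taking $\Pi=\one(|M-\mu|<\eta)$ on $\cH_{ab}$, which tends strongly to zero with $\eta$. We prove \eqref{eq:mourre} by induction on the energy $q^0$, in steps of $m/2$, for all sectors at once. The symbol $o(1)$ refers to $\tau\to\infty$ with $L=L(\tau)$ sufficiently large.

Put $\mathbf U=(H^{(2)})^{1/2}\bB H^{-1/2}$. By Lemma \ref{lem:loc}, $\mathbf U$ is isometric orthogonally to the vacua, up to $o(1)$. To the same accuracy it intertwines smooth functions of $(H,P)$ with the same functions of the total energy-momentum of the three factors. It likewise intertwines $V_\tau$ with
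\[
V_\tau^{\rm tot}=\sum_{i=1}^3V_\tau^{(i)}+\sum_{i=1}^3H^{(i)}(\sv^{(i)}-\sv^{\rm tot})^2 .
\]
So we may assume that $\mathbf U\psi$ has total energy-momentum near $q$.

Consider first a component of $\mathbf U\psi$ in which at least two factors are orthogonal to the vacua. Each of them has energy at most $q^0-m/2$. We use the induction hypothesis, Proposition \ref{prop:virial} and a smooth partition of unity in momentum space, whose members commute with $V_\tau$ up to $O(1/\tau)$. For every $\eta>0$ this gives $\theta_\eta>0$ such that, on each of these factors,
\[
V_\tau\ge\theta_\eta\,\one\big({\rm dist}(M,\Sigma)\ge\eta\big)-o(1),
\]
where $\Sigma$ is the set belonging to the sector of the factor. If all these distances and all $|\sv^{(i)}-\sv^{\rm tot}|$ are below $\eta$, then the total mass is within $O(\eta)$ of $\Sigma'_{ab}$. For small $\eta$ and $\Delta$ this is excluded. Hence $V_\tau^{\rm tot}\ge4\theta-o(1)$ on these components, for some $\theta>0$.

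On the remaining component both outer factors are vacua, and $V_\tau^{\rm tot}\ge-o(1)$. With $\psi'=H^{-1/2}\psi$ we conclude that, for some fixed $\tau$ and $L$,
\[
\langle\psi,V_\tau\psi\rangle\ge3\theta-\const\,\|(Q_0\otimes1\otimes Q_0)\bB\psi'\|^2 .
\]
By Lemma \ref{lem:loc}(c), at the expense of $\theta$ we may replace the last term by a finite sum of terms $\int|\langle\phi,U(0,y)\psi'\rangle|^2dy$. Here $\phi$ is a multiple of $J_{[0,L]}^*(\Omega_a\otimes\chi\otimes\Omega_b)$ with $\chi\in\cD_1$. So $\phi$ lies in the domain of $K$ and is orthogonal to the vacua.

For such a vector and a bounded smooth increasing function $f$,
\[
m\langle\phi,f'(P)\phi\rangle\le\langle\phi,i[f(P),K]\phi\rangle\le2\|f\|_\infty\|\phi\|\,\|K\phi\| .
\]
Thus the spectral measure of $P$ in $\phi$ has a density bounded by $\const\,\|\phi\|\,\|K\phi\|$. The same holds for $\Pi\phi$. By Plancherel's theorem the integral is at most $\const\,\|\Pi\phi\|\,\|\Pi K\phi\|$. After rescaling the $\phi_i$ we have \eqref{eq:mourre}, with $2\theta$, for one value of $\tau$. Since $V_{\tau'}=(V_\tau)_{\tau'}+O(\tau/\tau')$, it holds with $\theta$ for all large $\tau'$.
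\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
(a) Suppose that $\cH^1_{ab}$ contains infinitely many orthogonal irreducible subrepresentations whose masses converge to $\mu\notin\Sigma'_{ab}$. Their projections $\Pi_n$ tend strongly to zero. Take $q=(\mu,0)$ in Proposition \ref{prop:mourre}. For large $n$, the range of $\Pi_n$ contains a unit vector $\psi$ with energy-momentum in $\Delta$. It satisfies $\langle\psi,V_\tau(t,0)\psi\rangle\ge\theta/2$ for all $t$ and all large $\tau$. This contradicts Lemma \ref{lem:indiv}.

Consequently $\Sigma_{ab}$ is the union of $\Sigma'_{ab}$ and the countable set of eigenvalues. Below $E$, the set $\Sigma'_{ab}$ is built from finitely many sets $\Sigma_{cd}\cap[0,E-m]$. Countability follows by induction on $E$.

(b) By Lemma \ref{lem:indiv}, a one particle vector with velocities in $(v,v')$ belongs to $\cH^{>v}\cap\cH^{<v'}$. So the ordered products are defined by Proposition \ref{prop:product}. Fix a partition of the velocities by regular points. The iterated cut is then a unitary which maps the products with at most one particle in each interval to the corresponding elementary tensors. By associativity, these identifications are compatible with refinement of the partition. Since $\sv$ has absolutely continuous spectrum, such tensors are total in $\mathcal F_{ab}$. We obtain an isometry which intertwines the translations. Let $\cH^{\rm out}$ be the sum of its ranges over all sectors.

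On $\cH^{\rm out}$ we have $\cE(g)=\sum_iH^{(i)}g(\sv^{(i)})$. Hence $\cH^{\rm out}\cap\cH^{<v}$ is spanned by the products with all velocities below $v$, and similarly for $\cH^{>v}$.

The space $\cH^{\rm out}$ contains all vectors of energy below $m$. Suppose that it contains all vectors of energy at most $E-m$. Let $\psi\in\cH_{ab}$ have energy at most $E$ and be orthogonal to $\cH^{\rm out}$. The component of $J_v\psi$ in which neither factor is a vacuum lies in $(\cH^{\rm out}\cap\cH^{<v})\otimes(\cH^{\rm out}\cap\cH^{>v})$. The operator $J_v^*$ maps this space into $\cH^{\rm out}$, so the component vanishes. Thus $\psi$ is indivisible, and so are its spectral components.

By Lemma \ref{lem:indiv} and the last statement of Proposition \ref{prop:mourre}, the spectral measure of $M$ in $\psi$ vanishes outside $\Sigma_{ab}$. This set is countable. Therefore $\psi\in\cH^1_{ab}\subset\cH^{\rm out}$, and $\psi=0$. Induction on $E$ gives $\cH^{\rm out}=\cH$. The arguments for $t\to-\infty$ are the same.
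\end{proof}

\begin{rem}\rm
The given vacuum space is $\cH_{00}$. By the theorem it is spanned by the closed chains of particles which start and end in the vacuum $0$. If $\cV=\{0\}$, this is asymptotic completeness in the usual sense. Otherwise some $\cH^1_{0c}$ with $c\ne0$ is nonzero. Then solitons exist as particles, and the chains containing them are exactly the states which the neutral Haag-Ruelle theory misses.
\end{rem}

\section{Conclusion and Outlook}

We have shown that in two dimensions the split property for wedges and a phase space bound imply a complete particle interpretation. The mass gap, the additional vacua, the soliton sectors and the particles are all obtained from the given vacuum representation. Particles are understood to include stable ones whose mass shells are embedded in the continuum; we do not exclude these. The entropy bound (P2) enters only through Lemma \ref{lem:gap} and Lemma \ref{lem:twist}(a). The theorems therefore also apply to any net with (S) and (P1) for which these two statements are known by other means.

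For the sine-Gordon net of \cite{BFR} the hypotheses remain to be checked. One needs a vacuum representation with property (S) and, by Remark \ref{rem:box}, a local Hamiltonian dominated by the energy whose pressure is exponentially small at low temperature. This would yield the charged sectors and a unitary S-matrix on all states. One could then ask whether this S-matrix factorizes, and whether the net agrees with one constructed from it by the method of \cite{Lechner}. The $P(\phi)_2$ models at phase coexistence are a second natural test.

\end{document}
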